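\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\type}[2]{\mathtt{#1}_{#2}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\title[Property $(T)$ for Kac--Moody groups over $\Z$]
{Property $(T)$ for Kac--Moody groups\\ over the integers}
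\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Kac--Moody groups $\type{E}{10}(\Z)$ and $\type{E}{11}(\Z)$ have Kazhdan's property $(T)$. More generally, a $2$-spherical Kac--Moody group over a finitely generated commutative ring has property $(T)$, with an explicit Kazhdan constant, whenever the spectral radius of its diagram is less than $q^{1/2}+q^{-1/2}$, where $q$ is the order of the smallest residue field. This is the threshold known over the field $\F_q$ itself. The method replaces the building by a weighted Laplacian on the Weyl group.
\end{abstract}

\maketitle

\section{Introduction}

A group $G$ with a finite generating set $\Sigma$ has Kazhdan's property $(T)$ if there is $\kappa>0$ such that, in every unitary representation without non-zero invariant vectors, each unit vector is moved at least $\kappa$ by some element of $\Sigma$. The best such $\kappa$ is the \emph{Kazhdan constant} $\kappa(G,\Sigma)$. The first infinite examples were higher-rank lattices \cite{Kaz}, among them Chevalley groups over $\Z$.

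For Chevalley groups one no longer needs an ambient Lie group, since the root system is enough. Ershov--Jaikin-Zapirain--Kassabov \cite{EJK} used it to prove property $(T)$ in rank at least two over every finitely generated commutative ring. Kaluba--Kielak \cite{KK} obtained explicit Kazhdan constants over $\Z$ by splitting the square of the Laplacian along subsystems of rank two. They were after a method that depends only on how such pieces fit together, and it is natural to ask whether the root system has to be finite.

Infinite root systems give Kac--Moody groups. A generalised Cartan matrix $A=(a_{st})$ of size $n$ and a commutative ring $R$ determine a Steinberg group $\St_A(R)$ and its quotient, the simply connected Kac--Moody group $G_A(R)$. The best known example of indefinite type over $\Z$ is $\type{E}{10}(\Z)$, proposed as a duality group by Hull--Townsend \cite{HT}. We assume that $A$ is \emph{$2$-spherical}, that is, $a_{st}a_{ts}\leqslant3$ for $s\neq t$. Otherwise the groups over finite fields act on trees without fixed points.

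Over large finite fields, property $(T)$ follows from the work of Dymara--Januszkiewicz \cite{DJ}, because the groups are then lattices in products of automorphism groups of buildings \cite{CG,Rem}. No such lattice embedding is available over $\Z$. Ershov--Rall--Zhang \cite{ERZ} found an algebraic proof for rings whose residue fields are all large in terms of $n$, their bound in the simply laced case being $(2n-2)^2$. This excludes $\Z$. As far as we know, no Kac--Moody group of indefinite type over $\Z$ was known to have property $(T)$.

We show that a ring need only satisfy the condition already known for its smallest residue field. Let $N$ be the symmetric matrix with zero diagonal and other entries $\sqrt{a_{st}a_{ts}}$, and let $\rho(A)$ be its largest eigenvalue. For simply laced types $N$ is the adjacency matrix of the Dynkin diagram. Let $W$ be the Weyl group and $\ell$ its length function.

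\begin{thmx}\label{main}
Let $A$ be an indecomposable $2$-spherical generalised Cartan matrix of size $n\geqslant2$. Let $R\neq0$ be a finitely generated commutative ring whose smallest residue field has $q$ elements. If
\begin{equation}\label{threshold}
\rho(A)<q^{1/2}+q^{-1/2},
\end{equation}
then $\St_A(R)$ and $G_A(R)$ have property $(T)$.

More precisely, let $G$ be a quotient of $\St_A(R)$. For each bond of the diagram choose a finite set of root elements generating the corresponding rank-two subgroup of $G$. Let $\kappa_0>0$ be the least of the Kazhdan constants of these subgroups, and let $\Sigma$ be the union of the chosen sets. Then
\[
\kappa(G,\Sigma)\geqslant\frac{\kappa_0^2}{4}\sqrt{\frac{\lambda}{n\zeta}},
\]
where
\[
\lambda=1-\frac{\rho(A)\sqrt q}{q+1}
\qquad\text{and}\qquad
\zeta=\sum_{w\in W}\frac{(2\ell(w)+1)^2}{q^{\ell(w)}}<\infty .
\]
\end{thmx}

Since $q\geqslant2$, diagrams with $\rho(A)<3/\sqrt2$ impose no condition on the residue fields. These include the diagrams obtained from an exceptional finite type by attaching an arbitrarily long tail at the affine node.

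\begin{corx}\label{cor}
Suppose that the diagram of $A$ is a simply laced tree with three leaves, a path whose only multiple bond is one double bond, a path whose only multiple bond is a triple bond at one end, or an affine diagram with at least three vertices. Then $G_A(R)$ has property $(T)$ for every finitely generated commutative ring $R$. In particular, $\type{E}{n}(\Z)$ has property $(T)$ for every $n\geqslant6$.
\end{corx}

Table~\ref{table} lists some instances of Theorem~\ref{main}. None of its conditions involves the rank. Over $\Z$, the computations of \cite{KK} allow one to take $\kappa_0=0.28$; see Remark~\ref{constants}. Our proofs use no computer calculations.

\begin{table}[ht]
\begin{tabular}{@{}lll@{}}\toprule
diagram & $\rho(A)$ & sufficient for $(T)$\\\midrule
finite or affine, $2$-spherical & $\leqslant2$ & any $q$\\
$\type{E}{6},\type{E}{7},\type{E}{8},\type{F}{4},\type{G}{2}$ with a tail & $<3/\sqrt2$ & any $q$\\
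simply laced tree, valency $\leqslant D$ & $<2\sqrt{D-1}$ & $q\geqslant4D-6$\\
simply laced, valency $\leqslant D$ & $\leqslant D$ & $q\geqslant D^2-2$\\\bottomrule
\addlinespace
\end{tabular}
\caption{Instances of Theorem~\ref{main}. Here $D\geqslant2$.}\label{table}
\end{table}

The proof has two parts. Over $\F_q$, an equivariant map from the negative building to a representation of the positive unipotent group $U^+$ is a function on $W$, and the natural norm gives $w$ the weight $q^{-\ell(w)}$. We keep this space of functions over an arbitrary ring, although it no longer comes from a building. The key point is that the angles in rank two obey exactly the same bounds as over $\F_q$. This comes down to counting zeros of polynomials with multiplicity. It follows that almost invariant vectors lie close to vectors fixed by $U^+$, and also close to vectors fixed by $U^-$. In the second part we show that these two fixed spaces are nearly parallel only when there are $G$-invariant vectors.

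\subsection*{Related work}

Condition \eqref{threshold} says that the cosine matrix of the building over $\F_q$ is positive definite. This is Kassabov's criterion \cite{Kas}, which refines \cite{DJ,EJ}; see \cite{Opp,CT} for its use on buildings, and \cite{Mar} for higher analogues for twin building lattices. Caprace--Lou\'e--Thom \cite{CLT} recently showed that property $(T)$ can fail below this threshold. For compact hyperbolic types they obtain, under a non-degeneracy assumption, an alternative between property $(T)$ and the Haagerup property. Since $G_A(R)$ maps onto $G_A(\F_q)$, condition \eqref{threshold} cannot be relaxed in those types. We do not use their result, and we prove no converse to Theorem~\ref{main} here.

Several ingredients have precedents. Weighted spaces on Coxeter groups were studied by Dymara \cite{Dym}. Spectral measures of abelian unipotent subgroups go back to Burger \cite{Bur} and Shalom \cite{Sha99}. For a simple bond, our rank-two inequality is the bound $q^{-1/2}$ for Heisenberg groups from \cite{EJ}. The second part of the proof is a quantitative, linear version of the normaliser arguments of Shalom \cite{Sha06} and Mimura \cite{Mim}.

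\section{Roots and weighted Laplacians}\label{sec:general}

Throughout, $A$, $R$ and $q$ are as in Theorem~\ref{main}, and \eqref{threshold} holds. The ring $R$ is countable and Noetherian, its residue fields are finite, and every non-zero $R$-module has at least $q$ elements. All representations are unitary. We write $\cH^K$ for the space of vectors fixed by a group $K$, and $p_K$ for the orthogonal projection onto it.

\subsection{Root systems and Steinberg groups}

Let $S$ index $A$; we identify it with the generating set of $W$. Distinct $s,t\in S$ are joined by a bond of multiplicity $k_{st}=a_{st}a_{ts}$. Let $\Phi=\Phi^+\sqcup\Phi^-$ be the set of real roots, with simple roots $\alpha_s$. For $J\subseteq S$ we write $W_J$ and $\Phi_J$ for the parabolic subgroup and its roots. Two roots form a \emph{prenilpotent pair} if one element of $W$ makes both positive and another makes both negative.

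\begin{dfn}
The group $\St_A(R)$ has generators $x_\alpha(r)$, with $\alpha\in\Phi$ and $r\in R$, and the following relations:
\begin{enumerate}
\item $x_\alpha(r)x_\alpha(r')=x_\alpha(r+r')$;
\item $[x_\alpha(r),x_\beta(r')]=\prod x_{i\alpha+j\beta}(C_{\alpha\beta ij}r^ir'^j)$ for prenilpotent pairs $\alpha\neq\beta$, the product being over $i,j\geqslant1$ with $i\alpha+j\beta\in\Phi$;
\item $n_sx_\alpha(r)n_s^{-1}=x_{s\alpha}(\pm r)$, where $n_s=x_{\alpha_s}(1)x_{-\alpha_s}(-1)x_{\alpha_s}(1)$.
\end{enumerate}
The integers $C_{\alpha\beta ij}$ and the signs come from the Kac--Moody algebra; see \cite{Tit,All}. Adding the torus relations gives $G_A(R)$.
\end{dfn}

Fix a quotient $G$ of $\St_A(R)$. Inside it put $X_\alpha=x_\alpha(R)$ and
\[
L_s=\langle X_{\alpha_s},X_{-\alpha_s}\rangle,\qquad
L_{st}=\langle L_s,L_t\rangle,\qquad
U^\pm=\langle X_\alpha:\alpha\in\Phi^\pm\rangle .
\]
By (3), the groups $L_s$ generate $G$, and $L_{st}$ is a quotient of the Steinberg group of the finite root system $\Phi_{st}$. The positivity of $\kappa_0$ is the rank-two case of the following result.

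\begin{thm}[\cite{EJK}]
The Steinberg group of a finite reduced irreducible root system of rank at least two over a finitely generated commutative ring has property $(T)$.
\end{thm}

A \emph{plane} is a set of roots $\Psi=w\Phi_{st}$ with $s\neq t$; the planes $\Phi_{st}$ are \emph{standard}. We may take $w$ of minimal length in $wW_{st}$. Then $\Psi^+=\Psi\cap\Phi^+$ equals $w\Phi_{st}^+$ and has base $w\alpha_s,w\alpha_t$. We put $U_\Psi=\langle X_\gamma:\gamma\in\Psi^+\rangle$, and abbreviate $U_{\Phi_{st}}$ to $U_{st}$. By (3), the root groups of $\Psi$ are simultaneously conjugate to those of $\Phi_{st}$.

For $w\in W$ let
\[
\Inv(w)=\Phi^+\cap w\Phi^-,\qquad U_w=\langle X_\alpha:\alpha\in\Inv(w)\rangle .
\]
When $\ell(wu)=\ell(w)+\ell(u)$ we have $\Inv(wu)=\Inv(w)\sqcup w\Inv(u)$.

\begin{lem}\label{normal}
Let $|J|\leqslant2$ and let $w$ have minimal length in $wW_J$. Then $X_\beta$ normalises $U_w$ for every $\beta\in w\Phi_J^+$.
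\end{lem}

\begin{proof}
Take $\alpha\in\Inv(w)$. Both $\alpha$ and $\beta$ lie in $\Inv(ww_J)$, where $w_J$ is the longest element of $W_J$, so they form a prenilpotent pair. The negative root $w^{-1}\alpha$ is not in $\Phi_J$, so it has a negative coefficient outside $J$. The same holds for $w^{-1}(i\alpha+j\beta)$ when $i,j\geqslant1$. Hence every root occurring in $[X_\alpha,X_\beta]$ lies in $\Inv(w)$.
\end{proof}

Everything we prove about positive roots also holds for negative roots, with the same proof.

\subsection{A Laplacian on the Weyl group}

\begin{dfn}\label{space}
Let $\cH$ be a representation of $U^+$ and let $z>1$ be real. We define $\cM$ to be the Hilbert space of functions $\varphi\colon W\to\cH$ such that $\varphi(w)\in\cH^{U_w}$ for all $w$ and
\[
\|\varphi\|^2=\sum_{w\in W}z^{-\ell(w)}\|\varphi(w)\|^2<\infty .
\]
Let $\cM_s$ consist of the functions with $\varphi(ws)=\varphi(w)$ for all $w$, and let $\Delta_s$ be the projection onto $\cM_s^\perp$. The \emph{Laplacian} is $\Delta=\sum_s\Delta_s$.
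\end{dfn}

Every positive root lies in some $\Inv(w)$. So the functions in $\ker\Delta$ are constant, with value in $\cH^{U^+}$. Replacing $\varphi(w)$ by $\varphi(ws)$ whenever $ws>w$ produces an element of $\cM_s$, and therefore
\begin{equation}\label{energy}
\langle\Delta\varphi,\varphi\rangle\leqslant\sum_{s\in S}\ \sum_{w:\,ws>w}z^{-\ell(w)}\|\varphi(w)-\varphi(ws)\|^2 .
\end{equation}

For closed subspaces $V,V'$ of a Hilbert space, let $\cos(V,V')$ be the supremum of $|\langle v,v'\rangle|$ over $v\in V$ and $v'\in V'$ of norm at most one and orthogonal to $V\cap V'$. It is unchanged when both subspaces are replaced by their orthogonal complements \cite{Deu}.

The next result is proved in Section~\ref{sec:two}.

\begin{thm}\label{ranktwo}
Consider a finite root system of rank two, with simple reflections $s,t$ and a bond of multiplicity $k\in\{0,1,2,3\}$. Let $\cH$ be a representation of its positive unipotent group over $R$, and form $\cM$ as in Definition~\ref{space}. If $z\leqslant q$, or if $\cH$ is trivial, then
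\begin{equation}\label{angle}
\cos(\cM_s,\cM_t)\leqslant\frac{\sqrt{kz}}{z+1}.
\end{equation}
\end{thm}

We return to arbitrary rank and argue as in Kassabov's criterion.

\begin{prop}\label{gap}
If $z\leqslant q$, or if $\cH$ is trivial, then
\[
\Delta^2\geqslant\Big(1-\frac{\rho(A)\sqrt z}{z+1}\Big)\Delta .
\]
\end{prop}

\begin{proof}
Fix $s\neq t$. The spaces $\cM$, $\cM_s$ and $\cM_t$ split orthogonally along the cosets $wW_{st}$. Take $w$ minimal in its coset and put $\Psi=w\Phi_{st}$. By Lemma~\ref{normal}, $U_\Psi$ acts on $\cH^{U_w}$. Up to the factor $z^{-\ell(w)}$ in the squared norm, the summand at $wW_{st}$ is the rank-two space of this representation. So Theorem~\ref{ranktwo} gives
\[
\cos(\cM_s^\perp,\cM_t^\perp)=\cos(\cM_s,\cM_t)\leqslant c_{st}:=\frac{\sqrt{k_{st}z}}{z+1}.
\]
The vectors $\Delta_s\varphi$ and $\Delta_t\varphi$ have the same component in $\cM_s^\perp\cap\cM_t^\perp$. Hence $\re\langle\Delta_s\varphi,\Delta_t\varphi\rangle\geqslant-c_{st}\|\Delta_s\varphi\|\|\Delta_t\varphi\|$, and
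\begin{align*}
\|\Delta\varphi\|^2
&\geqslant\sum_s\|\Delta_s\varphi\|^2-\sum_{s\neq t}c_{st}\|\Delta_s\varphi\|\|\Delta_t\varphi\|\\
&\geqslant\Big(1-\frac{\rho(A)\sqrt z}{z+1}\Big)\sum_s\|\Delta_s\varphi\|^2 .
\end{align*}
The last sum is $\langle\Delta\varphi,\varphi\rangle$.
\end{proof}

\begin{lem}\label{growth}
The series $\zeta$ converges.
\end{lem}

\begin{proof}
Let $b_j$ be the number of elements of length $j$, and let $\omega=\lim b_j^{1/j}$. It suffices to show that $\omega<q$. Suppose not, and form $\cM$ with the trivial representation $\cH=\mathbb C$ and $z=\omega$. The sequence $b_j$ is submultiplicative, so $b_j\geqslant\omega^j$. Thus $\cM$ contains no non-zero constant, and $\ker\Delta=0$. As $\sqrt z/(z+1)$ decreases for $z>1$, Proposition~\ref{gap} gives $\Delta\geqslant\lambda$.

For $0<\tau<1$ the function $\varphi(w)=\tau^{\ell(w)}$ lies in $\cM$, and \eqref{energy} gives $\langle\Delta\varphi,\varphi\rangle\leqslant n(1-\tau)^2\|\varphi\|^2$. This is a contradiction for $\tau$ near $1$.
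\end{proof}

\begin{prop}\label{unipotent}
For every vector $\xi$ in a representation $\cH$ of $G$,
\[
\dist(\xi,\cH^{U^\pm})\leqslant\sqrt{\frac{n\zeta}{\lambda}}\ \max_{s\in S}\dist(\xi,\cH^{L_s}).
\]
\end{prop}

\begin{proof}
Call the maximum $\eta$. Take $z=q$ and $\varphi(w)=p_{U_w}\xi$. This function lies in $\cM$ by Lemma~\ref{growth}. Suppose that $ws>w$, and put $\beta=w\alpha_s$. By Lemma~\ref{normal} we have $p_{U_{ws}}=p_{U_w}p_{X_\beta}$, so
\[
\|\varphi(w)-\varphi(ws)\|\leqslant\dist(\xi,\cH^{X_\beta}).
\]
The group $X_\beta$ is conjugate to $X_{\alpha_s}$ by a product of $\ell(w)$ elements $n_t\in L_t$, each of which moves $\xi$ by at most $2\eta$. So the right side is at most $(2\ell(w)+1)\eta$, and \eqref{energy} gives $\langle\Delta\varphi,\varphi\rangle\leqslant n\zeta\eta^2$. Since $\varphi(1)=\xi$, Proposition~\ref{gap} yields
\[
\lambda\dist(\xi,\cH^{U^+})^2\leqslant\lambda\dist(\varphi,\ker\Delta)^2\leqslant n\zeta\eta^2 .\qedhere
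\]
\end{proof}

\subsection{Opposite unipotent subgroups}

\begin{dfn}
For a subgroup $B\leqslant U^+$ and $s\in S$, put
\[
B(s)=\langle U_\Psi:\Psi\text{ is a plane},\ \alpha_s\in\Psi,\ U_\Psi\leqslant B\rangle .
\]
We call $B$ \emph{balanced} if it contains all the groups $U_{st}$, and $B(s)=B$ for every $s$. Balanced subgroups of $U^-$ are defined in the same way.
\end{dfn}

We construct such subgroups in Section~\ref{sec:km}. The following lemma is the reason for the definition.

\begin{lem}\label{commute}
If $B$ is balanced, then $p_B$ commutes with every $p_{L_s}$ in every representation of $G$.
\end{lem}

\begin{proof}
If a plane $\Psi$ contains $\alpha_s$, then $\alpha_s$ belongs to the base of $\Psi^+$, because it has height one. The commutator relations show that $L_s$ normalises $\langle X_\gamma:\gamma\in\Psi^+\smallsetminus\{\alpha_s\}\rangle$. Let $M$ be generated by these groups, for the planes in the definition of $B(s)$. Then $L_s$ normalises $M$, and $B=\langle X_{\alpha_s},M\rangle$. So $\cH^M$ is $L_s$-invariant, and
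\[
p_{L_s}\cH^B\subseteq p_{L_s}\cH^M=\cH^M\cap\cH^{L_s}\subseteq\cH^B .\qedhere
\]
\end{proof}

\begin{thm}\label{criterion}
If $U^+$ and $U^-$ contain balanced subgroups $B^+$ and $B^-$, then $\kappa(G,\Sigma)$ satisfies the bound of Theorem~\ref{main}.
\end{thm}

\begin{proof}
Let $\cH$ be a representation with $\cH^G=0$. Put $p_\pm=p_{B^\pm}$ and $\theta=1-\kappa_0^2/8$.

Fix $s$ and a neighbour $t$ of $s$. Let $u\in\cH^{B^+}$ and $v\in\cH^{B^-}$ be unit vectors orthogonal to $\cH^{L_s}$. Each root element of $L_{st}$ fixes $u$ or $v$, and so moves $u$ by at most $2\|u-v\|$. Since $u$ is orthogonal to $\cH^{L_{st}}$, we get $2\|u-v\|\geqslant\kappa_0$, that is, $\re\langle u,v\rangle\leqslant\theta$.

By Lemma~\ref{commute}, the operator $T=p_+p_-p_+$ commutes with $p_{L_s}$. We have just shown that its norm on $(\cH^{L_s})^\perp$ is at most $\theta^2$. Hence the spectral subspace of $T$ for $(\theta^2,1]$ lies in $\cH^{L_s}$. This holds for every $s$, so that subspace is zero, and $\|p_+p_-\|\leqslant\theta$.

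Now let $\xi$ be a unit vector moved at most $\varepsilon$ by each element of $\Sigma$. Then $\dist(\xi,\cH^{L_s})\leqslant\varepsilon/\kappa_0$ for every $s$. By Proposition~\ref{unipotent}, $\xi$ lies within
\[
d=\frac{\varepsilon}{\kappa_0}\sqrt{\frac{n\zeta}{\lambda}}
\]
of both $\cH^{B^+}$ and $\cH^{B^-}$. If $d<1$, then $\|p_+p_-\|\geqslant\cos(2\arcsin d)=1-2d^2$. In either case $d\geqslant\kappa_0/4$, which is the required bound on $\varepsilon$.
\end{proof}

\section{Groups of rank two}\label{sec:two}

In this section we prove Theorem~\ref{ranktwo}. Let $m=2,3,4,6$ for $k=0,1,2,3$ respectively, so that $\sqrt k=2\cos(\pi/m)$. List the positive roots $\gamma_1,\dots,\gamma_m$ in angular order, starting with a long simple root. Write $x_i=x_{\gamma_i}$ and $X_i=X_{\gamma_i}$, and put $X_i(J)=x_i(J)$ for an ideal $J$. The unipotent group is $U=X_1\cdots X_m$.

Let $P_i$ be the projection onto the vectors fixed by $X_1,\dots,X_i$, and $Q_j$ the projection onto those fixed by $X_m,\dots,X_{m-j+1}$. For $1\leqslant i,j<m$ put
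\[
E_i=P_i-P_{i+1},\qquad F_j=Q_j-Q_{j+1},\qquad
g_i=\frac{\sin((i+1)\pi/m)}{\sin(i\pi/m)} .
\]

\subsection{Completing squares}

The cosets $\{w,ws\}$ and $\{w,wt\}$ are the vertices of a $2m$-cycle whose edges are the elements of the dihedral group. A pair $(\varphi,\psi)\in\cM_s\times\cM_t$ is a function on these vertices. For $1\leqslant i\leqslant m$, exactly two of the cosets have longer element of length $i$. The values there are arbitrary vectors of $P_i\cH$ and $Q_i\cH$, which we write as $z^{i/2}u_i$ and $z^{i/2}v_i$. Then
\[
\|\varphi\|^2+\|\psi\|^2=(z+1)\sum_{i=1}^m\big(\|u_i\|^2+\|v_i\|^2\big),
\qquad 2\re\langle\varphi,\psi\rangle=\sqrt z\,\Theta,
\]
where
\[
\Theta=2\re\Big(\sqrt z\langle u_1,v_1\rangle+\sum_{i=1}^{m-1}\big(\langle u_i,u_{i+1}\rangle+\langle v_i,v_{i+1}\rangle\big)+\frac{\langle u_m,v_m\rangle}{\sqrt z}\Big).
\]
So \eqref{angle} is equivalent to the inequality
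\begin{equation}\label{cycle}
\Theta\leqslant\sqrt k\sum_{i=1}^m\big(\|u_i\|^2+\|v_i\|^2\big)
\end{equation}
for all $\varphi,\psi$ orthogonal to the constant functions. We may treat $\cH^U$ and its complement separately.

For the trivial representation, $\Theta$ is the form of a weighted cycle. Its symmetric eigenvectors are $u_i=v_i=z^{-i/2}$, with eigenvalue $z^{1/2}+z^{-1/2}$, and
\[
u_i=v_i=\sin\frac{ij\pi}m-\sqrt z\sin\frac{(i-1)j\pi}m\qquad(1\leqslant j<m),
\]
with eigenvalues $2\cos(j\pi/m)$. Changing the sign of $\psi$ gives the antisymmetric eigenvectors and negates the eigenvalues. The two extreme eigenvectors correspond to constant $\varphi$ and $\psi$. This proves \eqref{cycle} for trivial representations and all $z>1$.

From now on we assume that $\cH^U=0$. The group $X_2\cdots X_m$ is normal in $U$, so
\begin{equation}\label{last}
F_{m-1}P_1=Q_{m-1}P_1=p_U=0 .
\end{equation}

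\begin{lem}\label{reduction}
The bound \eqref{angle} holds if and only if
\[
z\sum_{j=1}^{m-2}g_j^{-1}\|F_ju\|^2\leqslant\sum_{i=1}^{m-2}g_i\|E_iu\|^2
\qquad\text{for all }u\in P_1\cH .
\]
\end{lem}

\begin{proof}
Here $u_m=v_m=0$, and there are no non-zero constant functions. Fix $u_1=u$ and minimise
\[
\sqrt k\sum_l\|u_l\|^2-2\re\sum_l\langle u_l,u_{l+1}\rangle
\]
over the other $u_l$. The expression splits along the spaces $E_i\cH$. In the $i$th of them the free variables are $E_iu_2,\dots,E_iu_i$, since $E_iu_l=0$ for $l>i$. Complete squares starting from the last variable, using $g_1=\sqrt k$ and $g_{l+1}=\sqrt k-1/g_l$. The minimum is $\sum_ig_i\|E_iu\|^2$.

The same applies to the $v_l$. So \eqref{cycle} is equivalent to
\[
2\sqrt z\re\langle u,v\rangle\leqslant\sum_ig_i\|E_iu\|^2+\sum_jg_j\|F_jv\|^2
\]
for all $u\in P_1\cH$ and $v\in Q_1\cH$. Now optimise over $v$, using $g_{m-1}=0$ and \eqref{last}.
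\end{proof}

This settles $m=2$. In the other cases it suffices to take $z=q$. After multiplying by $g_1$, we have to prove the following for $u\in P_1\cH$. For $m=3$ and $m=4$ respectively,
\begin{align}
q\|F_1u\|^2&\leqslant\|E_1u\|^2,\label{three}\\
q\big(\|F_1u\|^2+2\|F_2u\|^2\big)&\leqslant2\|E_1u\|^2+\|E_2u\|^2,\label{four}
\end{align}
and for $m=6$,
\begin{multline}\label{six}
q\big(\|F_1u\|^2+\tfrac32\|F_2u\|^2+2\|F_3u\|^2+3\|F_4u\|^2\big)\\
\leqslant3\|E_1u\|^2+2\|E_2u\|^2+\tfrac32\|E_3u\|^2+\|E_4u\|^2 .
\end{multline}

\subsection{Counting zeros}

For an ideal $J$, the Pontryagin dual $\widehat J$, written additively, is an $R$-module via $(r\chi)(a)=\chi(ra)$. The group $R$ acts on polynomials $f\in\widehat J[x]$ by the translations $f(x)\mapsto f(x+r)$. For $f\neq0$, let $\ord_rf$ be the least exponent occurring in $f(x+r)$.

\begin{lem}\label{zeros}
Let $\mu$ be a translation-invariant Borel probability measure on the non-zero polynomials in $\widehat J[x]$ of degree at most $d$. Then
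\[
\int\ord_0f\,d\mu(f)\leqslant\frac dq .
\]
\end{lem}

\begin{proof}
The coefficients of a given $f$ generate a non-zero finitely generated module, which has a simple quotient $R/\mathfrak m$. The image $\bar f$ of $f$ is a non-zero polynomial over this finite field, and $\ord_rf\leqslant\ord_{\bar r}\bar f$. Counted with multiplicity, $\bar f$ has at most $d$ zeros.

Let $(\Omega_l)$ be a F\o lner sequence in $(R,+)$. It equidistributes modulo every subgroup of finite index, so
\[
\limsup_l\frac1{|\Omega_l|}\sum_{r\in\Omega_l}\ord_rf\leqslant\frac d{|R/\mathfrak m|}\leqslant\frac dq .
\]
Each of these averages is bounded by $d$ and has the same integral as $\ord_0f$. The reverse Fatou lemma finishes the proof.
\end{proof}

We recall the commutator relations \cite{Ste}. Let $\alpha=\gamma_1$ and $\beta=\gamma_m$, and write $y_i=x_{\alpha+i\beta}$ for $0\leqslant i\leqslant k$. For $m=3,4$ the groups $y_i(R)$ commute with each other, and with a suitable choice of signs
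\begin{equation}\label{string}
x_m(r)y_i(a)x_m(-r)=\prod_{j=i}^ky_j\Big(\binom ji r^{j-i}a\Big).
\end{equation}
For $m=6$ we have $(y_0,y_1,y_2,y_3)=(x_1,x_2,x_4,x_5)$, and the remaining group $X_3=X_{2\alpha+3\beta}$ is central. The only non-trivial commutators among $X_1,\dots,X_5$ are
\[
[x_1(a),x_5(b)]=x_3(\pm ab),\qquad[x_2(a),x_4(b)]=x_3(\pm3ab),
\]
and \eqref{string} holds up to a factor in $X_3(a^2R)$.

Let $J$ be an ideal; if $m=6$, assume that $X_3(J^2)$ acts trivially. Then the groups $y_i(J)$ define a representation of the abelian group $J^{k+1}$. We identify its character $(\chi_0,\dots,\chi_k)$ with the polynomial $f=\sum\chi_ix^i$. By \eqref{string}, $X_m$ acts on these polynomials by translations. For $1\leqslant d,e\leqslant k$ define spectral projections
\begin{align*}
\Pi^d&\quad\text{for the set }\{f:\deg f=d\},\\
\Pi^0&\quad\text{for the set }\{f:f\text{ is constant}\},\\
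\Pi_e&\quad\text{for the set }\{f\neq0:\ord_0f=e\}.
\end{align*}
The projections with upper indices commute with $X_m$, and hence with $Q_1$.

\begin{lem}\label{abelian}
In this situation, every $u\in P_1\cH$ satisfies
\[
q\sum_{d=1}^k\frac kd\|Q_1\Pi^du\|^2\leqslant\sum_{e=1}^k\frac ke\|\Pi_eu\|^2 .
\]
\end{lem}

\begin{proof}
The vector $v=Q_1\Pi^du$ is fixed by $X_m$, so its spectral measure is translation invariant. By Lemma~\ref{zeros}, $\sum_ee\|\Pi_ev\|^2\leqslant\frac dq\|v\|^2$. The spectral measure of $u$ is carried by $\{f(0)=0\}$. So by Cauchy--Schwarz
\[
\|v\|^2=\sum_{e=1}^k\langle\Pi_e\Pi^du,\Pi_ev\rangle
\leqslant\Big(\sum_{e=1}^k\frac1e\|\Pi_e\Pi^du\|^2\Big)^{1/2}\sqrt{\frac dq}\,\|v\| .
\]
Thus $\frac qd\|v\|^2\leqslant\sum_e\frac1e\|\Pi_e\Pi^du\|^2$. Sum over $d$ and multiply by $k$.
\end{proof}

\subsection{Simple and double bonds}

Take $J=R$. For $m=3,4$ we have $E_e=\Pi_e$ and $F_j=Q_1\Pi^{k+1-j}$ for $1\leqslant e,j\leqslant k$. So Lemma~\ref{abelian} is exactly \eqref{three} or \eqref{four}.

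\subsection{The triple bond}

Let $m=6$. The ring $R$ has countably many ideals, and $X_3$ is central. Hence $\cH$ is a direct sum of subrepresentations, on each of which almost every character of $X_3\cong R$ has the same annihilator. Inequality \eqref{six} is additive, so we may assume that there is only one summand. Let $I$ be its annihilator. Then $X_3(I)$ acts trivially.

If $I=R$, take $J=R$. Then
\begin{align*}
(E_1,E_2,E_3,E_4)&=(\Pi_1,0,\Pi_2,\Pi_3),\\
(F_1,F_2,F_3,F_4)&=(Q_1\Pi^3,Q_1\Pi^2,0,Q_1\Pi^1),
\end{align*}
and Lemma~\ref{abelian} is \eqref{six}.

Now let $I\neq R$. Then $P_3=Q_4=0$, and \eqref{six} becomes
\begin{equation}\label{central}
qD(u)\leqslant3\|u\|^2-\|P_2u\|^2,
\end{equation}
where $D(u)=\|Q_1u\|^2+\frac12\|Q_2u\|^2+\frac12\|Q_3u\|^2$. We first prepare two estimates.

Let $J$ be an ideal and let $u\in P_1\cH$. The spectral measure of $u$ for $X_5(J)\times X_3$ is invariant under $(\psi,\chi)\mapsto(\psi+a\chi|_J,\chi)$ for all $a\in R$. The translates of $\{\psi=0\}$ by $a$ and $a'$ are disjoint unless $(a-a')J\subseteq I$. Therefore
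\begin{equation}\label{heisenberg}
\|p_{X_5(J)}u\|^2\leqslant\frac{\|u\|^2}{[R:(I:J)]},
\qquad(I:J)=\{a\in R:aJ\subseteq I\}.
\end{equation}

Next suppose that $J^2\subseteq I$, so that Lemma~\ref{abelian} applies. The projections $\Pi^0,\dots,\Pi^3$ are defined in terms of $X_2(J)$, $X_4(J)$ and $X_5(J)$. So they commute with $X_5$ as well as with $X_6$, and hence with $Q_2$. Moreover $Q_2\Pi^3=0$ and $Q_3\leqslant Q_2(\Pi^0+\Pi^1)$. It follows that
\[
D(u)\leqslant\|Q_1\Pi^3u\|^2+\tfrac32\|Q_1\Pi^2u\|^2+2\|Q_1\Pi^1u\|^2+\|\Pi^0u\|^2+\|Q_2\Pi^0u\|^2 .
\]
Let $u_*$ be the projection of $u$ onto the vectors fixed by $X_2(J)$ and $X_4(J)$. These groups commute with $X_1$, so $u_*\in P_1\cH$. We have $u_*=\Pi_3u+\Pi^0u$ and $\Pi^0u=p_{X_5(J)}u_*$. Lemma~\ref{abelian} now gives
\begin{multline}\label{layer}
qD(u)\leqslant3\|\Pi_1u\|^2+\tfrac32\|\Pi_2u\|^2+\|u_*\|^2\\
+(q-1)\|p_{X_5(J)}u_*\|^2+q\|p_{X_5}u_*\|^2 .
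\end{multline}
On the other hand $\|P_2u\|^2\leqslant\|\Pi_2u\|^2+\|u_*\|^2$, so
\begin{equation}\label{budget}
3\|u\|^2-\|P_2u\|^2\geqslant3\|\Pi_1u\|^2+2\|\Pi_2u\|^2+2\|u_*\|^2 .
\end{equation}
Thus \eqref{central} holds whenever the second line of \eqref{layer} is at most $\|u_*\|^2$.

\smallskip
\emph{Case 1: $R/I$ is infinite.} As $R$ is Noetherian, some prime $\mathfrak p\supseteq I$ has infinite index. Take $r\notin\mathfrak p$ and put $\tilde x(b)=x_6(r)x_1(b)x_6(-r)$. Then $[x_1(a),\tilde x(b)]=x_3(\pm r^3ab)$. Repeat the proof of \eqref{heisenberg} with $\tilde x(R)$ in place of $X_5(J)$. The translates by $a$ and $a'$ are now disjoint whenever $a-a'\notin\mathfrak p$, so $p_{\tilde x(R)}u=0$. Since $\tilde x(R)$ fixes $x_6(r)u$, this vector is orthogonal to $u$.

As $r$ runs over representatives of $R/\mathfrak p$, we therefore get infinitely many pairwise orthogonal vectors $x_6(r)u$. They have the same norm and the same image under $Q_1$. Hence $Q_1u=0$ and $D(u)=0$.

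\smallskip
\emph{Case 2: $R/I$ is finite and not reduced.} Choose an ideal $J\supsetneq I$ with $J^2\subseteq I$. Then $[R:(I:J)]\geqslant q$ and $[R:I]=[R:J][J:I]\geqslant q^2$. Apply \eqref{heisenberg} to $u_*$, once with $J$ and once with $R$. The second line of \eqref{layer} is at most
\[
\Big(\frac{q-1}q+\frac1q\Big)\|u_*\|^2=\|u_*\|^2 .
\]

\smallskip
\emph{Case 3: $R/I$ is a finite product of finite fields.} Take $J=I$. The group $K=X_1(I)\cdots X_5(I)$ is normal in $U$. On $(\cH^K)^\perp$ we have $\Pi^0u=0$, so the second line of \eqref{layer} vanishes. On $\cH^K$ the group $X_6(I)$ commutes with $U$, and $D$ vanishes on the complement of its fixed space. We may thus assume that all the groups $X_i(I)$ act trivially.

Let $\F$ be a field factor of $R/I$, of order $q'\geqslant q$. The groups $X_i(\F)$ give a representation of the unipotent group $U(\F)$, in which $X_3(\F)$ has no non-zero fixed vectors. Replacing each $X_i$ by $X_i(\F)$ can only increase $D(u)$ and $\|P_2u\|$. So it suffices to prove \eqref{central} for the ring $\F$, with $q'$ in place of $q$. By Lemma~\ref{reduction}, this is equivalent to \eqref{angle} for $U(\F)$ and $z=q'$.

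Consider the building of $\type{G}{2}(\F)$. By the Bruhat decomposition, the $U(\F)$-orbits of chambers are indexed by the Weyl group, with stabilisers $U_w$ and sizes $q'^{\,6-\ell(w)}$. Up to scaling, $\cM$ is therefore the space of equivariant $\cH$-valued functions on chambers, and $\cM_s$ consists of those constant on $s$-panels. All these functions have mean zero, since $U(\F)$ has no non-zero fixed vectors. The building is a generalised hexagon of order $(q',q')$, whose incidence graph has eigenvalues $\pm(q'+1)$, $\pm\sqrt{3q'}$, $\pm\sqrt{q'}$ and $0$ \cite{FH}. Hence $\cos(\cM_s,\cM_t)\leqslant\sqrt{3q'}/(q'+1)$.

\smallskip
This completes the proof of Theorem~\ref{ranktwo}.\qed

\section{Kac--Moody groups}\label{sec:km}

It remains to find balanced subgroups. We start with a generation lemma in the notation of Section~\ref{sec:two}; compare \cite{All}.

\begin{lem}\label{generation}
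The rank-two group $U$ is generated by
\begin{enumerate}
\item[(a)] $X_1$ and $X_m$, if $k<q$;
\item[(b)] $X_1$, $X_2$ and $X_m$, in all cases;
\item[(c)] $X_1$, $X_{m-1}$ and $X_m$, if $k\leqslant q$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $k\geqslant1$. As $U$ is nilpotent, a proper subgroup lies in the kernel of a non-trivial character. Let $\chi$ be a non-trivial character that kills $X_1$ and $X_m$. When $m=6$ it also kills $X_3=[X_1,X_5]$. Its restrictions to the groups $y_i(R)$ form a non-zero translation-invariant polynomial $f$ with $\ord_0f\geqslant1$. Lemma~\ref{zeros}, applied to the point mass at $f$, gives
\[
q\ord_0f\leqslant\deg f\leqslant k\leqslant3 .
\]
This is impossible if $k<q$. It is impossible if $\chi$ kills $X_2$, since then $\ord_0f\geqslant2$. It is also impossible if $k\leqslant q$ and $\chi$ kills $X_{m-1}$, since then $\deg f<k$.
\end{proof}

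\subsection{Simply laced types}

Call a bond \emph{exceptional} if its multiplicity is at least $q$. There are none when $A$ is simply laced or when $q\geqslant4$. In the absence of exceptional bonds, the group generated by the $X_{\alpha_s}$ contains every $U_{st}$ by Lemma~\ref{generation}(a). It is balanced, because the standard planes through any $\alpha_s$ contain all the simple roots. Together with Theorem~\ref{criterion}, this proves Theorem~\ref{main} in these cases, and in particular for $\type{E}{n}(\Z)$.

\subsection{Types with multiple bonds}

Consider the following conditions.
\begin{enumerate}
\item[(i)] No exceptional bond lies in a triangle of the diagram.
\item[(ii)] No two exceptional bonds share a vertex.
\item[(iii)] If $q=2$, the long end of each triple bond has no other neighbour.
\end{enumerate}

\begin{prop}\label{generic}
If \textup{(i)}--\textup{(iii)} hold, then the group $B$ generated by all the $U_{tt'}$ is balanced.
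\end{prop}

\begin{proof}
We must show that $U_{tt'}\leqslant B(s)$ when $s\notin\{t,t'\}$. The group $B(s)$ contains all simple root groups. So by Lemma~\ref{generation}(a) we may assume that the bond $tt'$ is exceptional. By (i), we can label its ends so that $s$ is not joined to $t'$. If $s$ is joined to neither end, let $t$ be the short one.

The plane $\Psi=t'\Phi_{st}$ has base $\alpha_s,\gamma$, where $\gamma=t'\alpha_t\in\Phi_{tt'}^+$. By (ii) we have $k_{st}<q$, so $U_\Psi=\langle X_{\alpha_s},X_\gamma\rangle\leqslant B$. Hence $X_\gamma\leqslant B(s)$.

If $t$ is the short end, then $\gamma$ is the root $\gamma_2$ of $\Phi_{tt'}$. If $t$ is the long end, then $\gamma=\gamma_{m-1}$, and $k_{tt'}\leqslant q$ by (iii). Lemma~\ref{generation}(b) or (c) gives $U_{tt'}\leqslant B(s)$.
\end{proof}

The spectral hypothesis leaves only two other kinds of diagram.

\begin{lem}\label{diagrams}
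Condition \textup{(i)} always holds. If \textup{(ii)} fails, the diagram is a path on three vertices with two double bonds. If \textup{(iii)} fails, it is a path that starts at the short end of a triple bond and has all other bonds simple.
\end{lem}

\begin{proof}
Write $\rho=\rho(A)$. Deleting vertices or lowering multiplicities does not increase $\rho$. If there is an exceptional bond, then either $q=2$ and $\rho^2<9/2$, or $q=3$ and $\rho^2<16/3$.

A triangle with a bond of multiplicity $k\geqslant q$ gives $\rho\geqslant\frac23(2+\sqrt k)$, by testing on a constant vector. The square of this number exceeds $5$ for $k=2$ and $6$ for $k=3$. This proves (i).

The multiplicities at any vertex sum to at most $\rho^2$. So if (ii) fails, then $q=2$, both bonds are double, and their common vertex has no further neighbour. A path with multiplicities $2,2,1$ has $\rho^2=(5+\sqrt{17})/2>9/2$. Hence there is no fourth vertex.

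Suppose that (iii) fails. Let $s_0$ and $s_1$ be the short and long ends of the triple bond. A path with multiplicities $1,3,1$ has $\rho^2=(5+\sqrt{21})/2>9/2$, so $s_0$ has no other neighbour. Follow the path $s_0,s_1,s_2,\dots$. If the claim is false, there is a first $j\geqslant1$ such that the bonds at $s_j$, other than the one to $s_{j-1}$, have total multiplicity at least two. Put $\rho_0=3/\sqrt2$ and
\begin{equation}\label{test}
y(s_0)=\sqrt{2/3},\qquad y(s_i)=2^{(1-i)/2}\quad(1\leqslant i\leqslant j).
\end{equation}
Put $y(t)=\sqrt{k_{s_jt}}\,y(s_j)/\rho_0$ for the remaining neighbours $t$ of $s_j$, and $y=0$ elsewhere. Then $Ny\geqslant\rho_0y$ in every coordinate; at $s_j$ this follows from $\sqrt2+2/\rho_0\geqslant\rho_0$. So $\rho\geqslant\rho_0$, a contradiction.
\end{proof}

\begin{prop}\label{affine}
If the diagram is a path on three vertices with two double bonds, then $U^+$ is balanced.
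\end{prop}

\begin{proof}
Here $W$ is a reflection group of the Euclidean plane, and positive roots correspond to walls. Our planes correspond to the sets of walls through a vertex. So with $B=U^+$, the group $B(s)$ contains $X_{\alpha_s}$ and every $X_\gamma$ whose wall crosses that of $\alpha_s$.

Let $\gamma\neq\alpha_s$ be a positive root whose wall is parallel to that of $\alpha_s$. It is not simple. Write $\gamma=w\alpha_t$ with $\ell(w)$ as small as possible, and choose $t'$ with $wt'<w$; then $t'\neq t$. By minimality, $\gamma$ is not in the base of $\Psi^+$, where $\Psi=w\Phi_{tt'}$. So $\Psi$ has type $\type{B}{2}$. The walls of its other three positive roots cross the wall of $\gamma$, and hence that of $\alpha_s$. Their root groups generate $U_\Psi$ by Lemma~\ref{generation}(b) or (c). Thus $X_\gamma\leqslant B(s)$.
\end{proof}

\subsection{The triple bond with a tail}

Let the diagram be the path $s_0,s_1,\dots,s_l$ of Lemma~\ref{diagrams}, with $l\geqslant2$ and simple roots $\alpha_0,\dots,\alpha_l$. Put $\beta_i=\alpha_0+\dots+\alpha_i$.

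\begin{prop}\label{tail}
The group $B=\langle X_{\alpha_i},X_{\beta_i}:0\leqslant i\leqslant l\rangle$ is balanced.
\end{prop}

\begin{proof}
By Lemma~\ref{generation}(a) and (b), $B$ contains every $U_{st}$. So it suffices to find, for all $i\geqslant1$ and $j\geqslant0$, a plane $\Psi$ containing $\beta_i$ and $\alpha_j$ with $U_\Psi\leqslant B$.

The reflections $s_1,\dots,s_l$ generate the symmetric group on $l+1$ letters. Write $\alpha_j=e_j-e_{j+1}$ for $j\geqslant1$. A permutation $\sigma$ sends $\alpha_0$ to $\beta_{\sigma(1)-1}$.

If $j=0$, take $\Psi=\sigma\Phi_{s_0s_1}$ with $\sigma(1)=1$ and $\sigma(2)=i+1$. Its base consists of $\alpha_1+\dots+\alpha_i$ and $\alpha_0$, whose sum is $\beta_i$. The root group of $\alpha_1+\dots+\alpha_i$ lies in $B$ by the relations of type $\type{A}{l}$. So $U_\Psi\leqslant B$ by Lemma~\ref{generation}(b).

If $j\geqslant1$ and $i\in\{j-1,j\}$, take $\Psi=\sigma\Phi_{s_0s_1}$ with $\sigma(1)=j$ and $\sigma(2)=j+1$. Its base is $\alpha_j,\beta_{j-1}$, with sum $\beta_j$, and Lemma~\ref{generation}(b) applies again.

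In the remaining cases take $\Psi=\sigma\Phi_{s_0s_2}$, where $\sigma$ sends $1,2,3$ to $i+1,j,j+1$. Then $\Psi^+=\{\beta_i,\alpha_j\}$.
\end{proof}

\subsection{The main results}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{diagrams}, one of Propositions~\ref{generic}, \ref{affine} and \ref{tail} applies. So $U^+$ contains a balanced subgroup, and by symmetry so does $U^-$. The result follows from Lemma~\ref{growth} and Theorem~\ref{criterion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We need $\rho(A)<3/\sqrt2$. Affine diagrams have $\rho(A)=2$. In the other cases, by the Perron--Frobenius theorem, it suffices to give a positive vector $y$ with $Ny\leqslant(3/\sqrt2)y$ and strict inequality in some coordinate. For a tree with three leaves take $y(s)=2^{-d(s)/2}$, where $d(s)$ is the distance to the branch vertex. For a path with a double bond use the same formula, with $d(s)$ the distance to the nearer end of that bond. For a path starting with a triple bond use \eqref{test} along the whole path. In each case the inequality is strict at a leaf.
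\end{proof}

\begin{rmk}\label{constants}
In $G_A(\Z)$ we have $n_s^4=1$. Behr \cite{Beh} showed that the Steinberg relations together with these relations present the simply connected Chevalley groups over $\Z$ of rank at least two. So for each bond, $L_{st}$ is a quotient of $\mathrm{SL}_3(\Z)$, $\mathrm{Sp}_4(\Z)$ or $\type{G}{2}(\Z)$. For the generators $x_\alpha(\pm1)$, the Kazhdan constants of these groups exceed $0.30$, $0.42$ and $0.28$ respectively \cite{KK}. Let $\Sigma$ consist of the elements $x_\alpha(\pm1)$ with $\alpha$ in a standard plane. Whenever $\rho(A)<3/\sqrt2$, Theorem~\ref{main} gives
\[
\kappa(G_A(\Z),\Sigma)\geqslant\frac1{52}\sqrt{\frac{1-\rho(A)\sqrt2/3}{n\zeta}},
\qquad\zeta=\sum_{w\in W}\frac{(2\ell(w)+1)^2}{2^{\ell(w)}} .
\]
The number $\zeta$ can be computed from the rational growth series of $W$. We do not expect this bound to be close to the true constant.
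\end{rmk}

\begin{thebibliography}{Sha06}

\bibitem[All]{All} D.~Allcock, \emph{Steinberg groups as amalgams}, Algebra Number Theory \textbf{10} (2016), 1791--1843.

\bibitem[Beh]{Beh} H.~Behr, \emph{Explizite Pr\"asentation von Chevalleygruppen \"uber $\Z$}, Math. Z. \textbf{141} (1975), 235--241.

\bibitem[Bur]{Bur} M.~Burger, \emph{Kazhdan constants for $\mathrm{SL}(3,\Z)$}, J. Reine Angew. Math. \textbf{413} (1991), 36--67.

\bibitem[CLT]{CLT} P.-E.~Caprace, A.~Lou\'e and A.~Thom, \emph{Metric structure in Hecke-induced modules for groups acting on buildings}, arXiv:2611.30901.

\bibitem[CT]{CT} P.-E.~Caprace and A.~Thom, \emph{On the Howe--Moore property for automorphism groups of buildings}, arXiv:2606.27993.

\bibitem[CG]{CG} L.~Carbone and H.~Garland, \emph{Lattices in Kac--Moody groups}, Math. Res. Lett. \textbf{6} (1999), 439--447.

\bibitem[Deu]{Deu} F.~Deutsch, \emph{The angle between subspaces of a Hilbert space}, in: Approximation theory, wavelets and applications, Kluwer, 1995, 107--130.

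\bibitem[Dym]{Dym} J.~Dymara, \emph{Thin buildings}, Geom. Topol. \textbf{10} (2006), 667--694.

\bibitem[DJ]{DJ} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

\bibitem[EJ]{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property $(T)$ for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem[EJK]{EJK} M.~Ershov, A.~Jaikin-Zapirain and M.~Kassabov, \emph{Property $(T)$ for groups graded by root systems}, Mem. Amer. Math. Soc. \textbf{249} (2017), no.~1186.

\bibitem[ERZ]{ERZ} M.~Ershov, A.~Rall and Z.~Zhang, \emph{Property $(T)$ for Kac--Moody groups over rings}, arXiv:1708.01968.

\bibitem[FH]{FH} W.~Feit and G.~Higman, \emph{The nonexistence of certain generalized polygons}, J. Algebra \textbf{1} (1964), 114--131.

\bibitem[HT]{HT} C.~Hull and P.~Townsend, \emph{Unity of superstring dualities}, Nuclear Phys. B \textbf{438} (1995), 109--137.

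\bibitem[KK]{KK} M.~Kaluba and D.~Kielak, \emph{Kazhdan constants for Chevalley groups over the integers}, arXiv:2306.12358.

\bibitem[Kas]{Kas} M.~Kassabov, \emph{Subspace arrangements and property $T$}, Groups Geom. Dyn. \textbf{5} (2011), 445--477.

\bibitem[Kaz]{Kaz} D.~Kazhdan, \emph{On the connection of the dual space of a group with the structure of its closed subgroups}, Funkcional. Anal. i Prilo\v zen. \textbf{1} (1967), 71--74.

\bibitem[Mar]{Mar} B.~Marchionna, \emph{Higher properties T and finiteness properties for twin building lattices}, arXiv:2611.10101.

\bibitem[Mim]{Mim} M.~Mimura, \emph{Superintrinsic synthesis in fixed point properties}, arXiv:1505.06728.

\bibitem[Opp]{Opp} I.~Oppenheim, \emph{Property $(T)$ for groups acting on affine buildings}, arXiv:2410.05716.

\bibitem[R\'em]{Rem} B.~R\'emy, \emph{Construction de r\'eseaux en th\'eorie de Kac--Moody}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999), 475--478.

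\bibitem[Sha99]{Sha99} Y.~Shalom, \emph{Bounded generation and Kazhdan's property $(T)$}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{90} (1999), 145--168.

\bibitem[Sha06]{Sha06} Y.~Shalom, \emph{The algebraization of Kazhdan's property $(T)$}, Proceedings of the ICM, Vol.~II, Eur. Math. Soc., 2006, 1283--1310.

\bibitem[Ste]{Ste} R.~Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.

\bibitem[Tit]{Tit} J.~Tits, \emph{Uniqueness and presentation of Kac--Moody groups over fields}, J. Algebra \textbf{105} (1987), 542--573.

\end{thebibliography}

\end{document}
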